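\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Th}{Theorem}
\renewcommand{\theTh}{\Alph{Th}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\Sph}{\mathcal S}
\newcommand{\U}{\mathcal U}
\newcommand{\R}{\mathcal R}
\newcommand{\bQ}{\mathbf Q}

\begin{document}

\title[Optimal stable ranges]{Optimal stable ranges for the automorphisms
of free groups with boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The automorphism groups of free groups with boundaries, and more generally
the mapping class groups of compact orientable $3$-manifolds modulo sphere
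twists, are known to be homologically stable with slope $1/2$. We prove
stability with slope $1$ rationally and with slope $(2p-2)/(2p-1)$ at a prime
$p$, and show that none of these slopes can be improved for this family. The
case $p=2$ rests on a theorem of Wang about $\Aut(F_n)$. Rationally and at
odd primes the ranges are new even for $\Aut(F_n)$. In particular
$H_i(\Aut(F_n);\Q)=0$ for $0<i<n$.
\end{abstract}

\maketitle

\section*{Introduction}

Once a family of groups is known to be homologically stable, one can ask where
the stable range really ends. This paper finds the optimal slope, one prime at
a time, for the groups $A^s_{n,k}$ of Hatcher and Wahl \cite{HW1}.

Fix a compact connected orientable $3$-manifold $N$. For $s\ge1$ let
$M^s_{n,k}$ be its connected sum with $n$ copies of $S^1\times S^2$, $k$ solid
tori and $s$ balls. The group $A^s_{n,k}$ is the mapping class group of
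$M^s_{n,k}$ relative to its boundary, divided by the twists along
$2$-spheres. When $N=S^3$ it is also the group of homotopy classes of
self-equivalences of a graph of rank $n+k$ that fix $s$ points and $k$
disjoint circles, and $A^1_{n,0}=\Aut(F_n)$. Adding a summand gives
stabilization maps that increase $n$, $k$ or $s$ by one.

The main theorem of \cite{HW1} says that these maps are isomorphisms on $H_i$
for $n\ge3i+3$. Its erratum and \cite{HW2} improve this to $n\ge 2i+2$, which
is the best range we know of for the whole family. More has been proved for
$\Aut(F_n)$. Hatcher and Vogtmann \cite{HV2} obtained slope $4/5$ rationally,
and this is still the range recorded in \cite{GVW}. Slope $2/3$ away from the
prime $2$ comes from the cellular methods of \cite{GKRW,KMP}. Recently Wang
\cite{Wa} proved that
\[
H_i(\Aut(F_n),\Aut(F_{n-1});\F_2)=0\quad\text{for } i<\tfrac23(n-1),\tag{W}
\]
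and that this slope is optimal. Our main result is the following.

\begin{Th}\label{A}
For every $N$, $k\ge0$ and $s\ge1$, the group
$H_i(A^s_{n,k},A^s_{n-1,k};\Lambda)$ vanishes when
\begin{enumerate}
\item[(i)] $\Lambda=\Q$ and $i<n$;
\item[(ii)] $\Lambda=\Z_{(p)}$ for an odd prime $p$, and
$i<\frac{2p-2}{2p-1}\,n$;
\item[(iii)] $\Lambda=\Z$ and $i<\frac23(n-1)$.
\end{enumerate}
All three stabilization maps out of $H_i(A^s_{n,k};\Lambda)$ are isomorphisms
when, respectively, $n\ge i+1$, \ $(2p-2)n\ge(2p-1)i+2$, or $2n\ge3i+4$.
\end{Th}

Only part (iii) uses (W). With Galatius's theorem \cite{G}, part (i) shows
that $\Aut(F_n)$ and $\Out(F_n)$ have no rational homology in degrees
$0<i<n$. The second theorem says that the new ranges are sharp.

\begin{Th}\label{B}
Let $N=S^3$ and $s\ge1$.
\begin{enumerate}
\item[(i)] If $k\ge1$ and $n$ is odd, then $H_n(A^s_{n,k};\Q)\ne0$.
\item[(ii)] If $k\ge0$, $p$ is an odd prime and $n=(2p-1)j$ with $j\ge1$, then
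\[H_{(2p-2)j}(A^s_{n,k},A^s_{n-1,k};\Z_{(p)})\ne0.\]
\end{enumerate}
\end{Th}

The slope in Theorem \ref{A}(iii) is optimal as well, since $\Aut(F_n)$ is a
retract of $A^s_{n,k}$ when $N=S^3$ and Wang's classes therefore persist. So
the optimal slope at every prime is $(2p-2)/(2p-1)$. For example, with
$\Z[1/2]$ coefficients $\Aut(F_n)$ has slope exactly $4/5$, whereas $GL_n(\Z)$
has slope $1$ by \cite{KMP}. One case of optimality is not settled here. We do
not know whether the rational slope exceeds $1$ when $N=S^3$ and $k=0$,
although the bound $i<n$ is attained by $H_4(\Aut(F_4);\Q)\neq0$ \cite{HV2}.

The proof for $\Aut(F_n)$ starts from the Degree Theorem of \cite{HV1} and
isolates the graphs that are not wedges at the basepoint. This is a concrete
form of the method of $E_\infty$-cells \cite{GKRW}. Randal-Williams \cite{RW}
has shown that slopes below $1$ are governed by the cells of rank $n$ and
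dimension $n-1$. The main new step is to show that there are no such cells for
$2\le n\le2p-2$, and to construct one for $n=2p-1$. We write graphs as Lie
words, following Kontsevich and Conant--Vogtmann \cite{CV}, and calculate with
the Fox pairing used by Massuyeau and Turaev \cite{MT}. The calculation was
suggested by the nonexistence of volume-preserving Butcher series \cite{CM}.
To pass to other $3$-manifolds we show that a complex of separating disks is
highly connected. Hepworth \cite{He} treated the splitting complex of a free
group, and our induction is modeled on Looijenga's for separating curves
\cite{Lo}.

Section 1 translates the lowest cells into Lie words, and Section 2 proves
that they vanish. Section 3 is independent of these and concerns separating
disks. Theorem \ref{A} is deduced in Section 4, and the classes of Theorem
\ref{B} are constructed in Section 5.

\section{Graphs and Lie words}

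In this section and the next, coefficients are in $\F=\F_p$ with $p$ odd, or
in $\F=\Q$, in which case we put $p=\infty$.

The spine $X$ of Auter space is a contractible cube complex with an action of
$\Aut(F_n)$. A cube is a pair $(G,J)$. Here $G$ is a marked graph of rank $n$
whose vertices other than the basepoint $v_0$ have valence at least three, and
$J\subset G$ is a forest. The cube is oriented by ordering the edges of $J$,
and its faces are obtained by collapsing one of these edges or deleting it
from $J$. We call the half-edges at $v_0$ \emph{hairs} and the components of
$G-v_0$ \emph{blocks}. A graph with $l$ hairs has \emph{degree} $2n-l$.
Collapsing an edge away from $v_0$ changes neither the degree nor the homotopy
type of $G-v_0$. Collapsing an edge at $v_0$ lowers the degree and does not
lower the number of blocks.

The Degree Theorem \cite{HV1} says that the subcomplex $X^q$ of graphs of
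degree at most $q$, which has dimension at most $q$, is $(q-1)$-connected. We
allow separating edges and a univalent basepoint. This does not affect the
homology of $X^q$, because the forests in a graph with a separating edge form
a cone. Hence the modules
\[K_q(n)=H_q(X^q,X^{q-1})\]
form a resolution $K(n)$ of the trivial module $\F$. Each of them is a direct
sum of parts indexed by the number of blocks and the first Betti number $g$ of
$G-v_0$. Let $Q(n)$ be the quotient complex given by the graphs with one
block, and let $\bQ(n)=Q(n)\otimes^{\mathbb L}_{\Aut(F_n)}\F$. A graph with
one block has degree $n-1+g$. So $\bQ(n)$ has no homology below degree $n-1$,
and $H_{n-1}\bQ(n)$ is dual to the space of invariant linear forms on
$Q_{n-1}(n)$ that vanish on boundaries.

To describe such forms, take an infinite set of \emph{letters}, all of odd
parity, with a free involution $y\mapsto y^*$. Let $U$ be the free associative
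superalgebra on the letters and $L\subset U$ the free Lie superalgebra. Give
$U$ the coproduct $\Delta$ for which letters are primitive, with counit
$\epsilon$. All signs follow the Koszul rule. The parity shift $\Pi L$ has an
odd symmetric bracket. Its monomials are rooted binary trees with letters on
the leaves and an ordering of the remaining edges, and the Jacobi identity
says that the three expansions of a $4$-valent vertex sum to zero.

A \emph{diagram} is a tensor product of monomials in which no letter is
repeated, and $y$ occurs exactly when $y^*$ does. Diagrams are taken up to
renaming the letters. Factors in $\Pi L$ are called \emph{hairs}, and factors
in $U$ or $L$ are called \emph{roots}. The graph of a diagram has a vertex for
each factor and an edge for each pair $\{y,y^*\}$.

Let $H$ be a trivalent tree with at least three leaves, labeled by distinct
letters, and with its interior edges ordered. Rooting $H$ at the leaf $y$ and
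putting this edge first gives a Lie monomial $H_y$. Let $D_H$ be the
derivation that sends $y^*$ to $H_y$ for each leaf $y$ and kills the other
letters. We always work modulo the \emph{cut relations} $D_Hm=0$, where $m$ is
any tensor product of monomials such that $H$ and $m$ together satisfy the
condition on letters. The terms of a cut relation have homotopy equivalent
graphs.

A combination of diagrams is \emph{symmetric} if, modulo cut relations, it is
invariant under permuting the hairs. On symmetric elements there is the
Chevalley--Eilenberg differential $d=\frac12\sum_i m_i$, where $m_i$ brackets
the hairs $i$ and $i+1$.

\begin{lem}\label{dictionary}
Invariant linear forms on the part of $K_q(n)$ with $g\le1$ correspond to
symmetric combinations of diagrams with no roots, $2n-q$ hairs, $n$ edges and
at most one cycle. For a form supported on $g=0$, composition with the
boundary map corresponds to $\pm d$.
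\end{lem}

\begin{proof}
Let $\tilde C$ be the part of the cubical chain complex of $(X^q,X^{q-1})$
with $g\le1$, with an ordering of the hairs added to each cube. The hairs
partition $F_n-\{1\}$ into nonempty sets according to how a reduced loop
begins, and the relative boundary map preserves this partition. So $\tilde C$
is a sum of copies of the unordered complex, and its homology lies in degree
$q$. The forms we want are the forms on $H_q(\tilde C)$ that are invariant
under $\Aut(F_n)$ and under reordering.

A graph with $g\le1$ has at most two automorphisms fixing all hairs. Thus
$\tilde C$ is a complex of projective $\F[\Aut(F_n)]$-modules, and it splits.
The $\Aut(F_n)$-invariant forms on $H_q(\tilde C)$ are therefore the invariant
$q$-cochains modulo coboundaries of invariant cochains. We associate to an
oriented cube the sum over $\Aut(F_n)$ of the translates of its dual cochain.

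In a $q$-cube, the $q$ vertices other than $v_0$ are trivalent and $J$ is a
spanning tree. Cutting the $n$ edges outside $J$ leaves a rooted binary tree
at each hair, and so gives a diagram. A $(q-1)$-cube is of one of two kinds.
Either $J$ spans and one vertex is $4$-valent, and the coboundary is a Jacobi
identity. Or $J$ has one component $H$ missing $v_0$, and the coboundary is
the sum over the edges joining $H$ to the other component, which is a cut
relation. This proves the first statement.

The boundary of a cycle in $K_{q+1}(n)$ is the sum over $i$ of the results of
collapsing the $i$th hair. This replaces the hair by two new ones. Averaging
over their two orderings shows that the transposed map is $\frac12\sum_i m_i$.
Collapsing a hair lowers $g$ by at most one, so no graphs with $g>1$ are
involved.
\end{proof}

Define a pairing $\eta\colon U\otimes U\to U$ by $\eta(uy,y^*u')=uu'$, and let
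it be zero on all other pairs of words. Each $D_H$ commutes with $\eta$. To
see this, add the Jacobi identities at the vertices of $H$. The two terms on
each interior edge cancel, leaving $\sum_y[y,H_y]=0$, that is,
$\sum_yD_H(yy^*)=0$. The part of the last sum that begins with $y^*$ and ends
with $y'^*$ gives $\eta(D_Hy,y')+(-1)^{|D_H|}\eta(y,D_Hy')=0$, and the general
case follows from this one. So $\eta$, like the product, $\Delta$ and
$\epsilon$, can be applied to the factors of a diagram. On graphs it contracts
an edge.

\begin{lem}\label{inject}
Consider diagrams with a factor $f_0$ in $L$ or $\Pi L$ and hairs
$f_1,\dots,f_l$. The maps $\eta_{0j}$ that replace $f_0$ and $f_j$ by the root
$\eta(f_0,f_j)\in U$ are jointly injective. In particular nothing is lost by
regarding a root in $L$ as a root in $U$.
\end{lem}

\begin{proof}
Suppose $f_0$ is not a letter. Let $H$ be its tree, with a new letter $z$ on
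the root. The cut relation for $H$ expresses the diagram by diagrams with
$f_0=z^*$. In such a diagram $z$ occurs in one hair $f_j$, and $f_j=z\cdot u$
for a unique $u\in U$, where
$z\cdot y_1\cdots y_r=[\cdots[z,y_1],\dots,y_r]$. We have
$\eta(z^*,z\cdot u)=u$, and $\eta_{0i}$ kills the diagram for $i\ne j$. The
map $\iota_j\colon u\mapsto z^*\otimes z\cdot u$ respects cut relations, and
with the appropriate signs $\sum_j\iota_j\eta_{0j}$ is the identity.
\end{proof}

The following notation will be convenient. Let $a$ stand for the root, if
there is one, and let $\Phi$ stand for a hair. We treat $a$ as even and $\Phi$
as odd. An expression $e$ built from $a$ and $r$ copies of $\Phi$ by the
operations above acts on a symmetric element $\zeta$: substitute the first $r$
hairs for the copies of $\Phi$, and make the value a root. Separating the
terms of $d$ that involve these hairs gives
\begin{equation}\label{leibniz}
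d(e\zeta)=\pm e(d\zeta)\pm\dot e\,\zeta ,
\end{equation}
where the dot is the odd derivation with $\dot\Phi=\Phi^2$ and $\dot a=0$. The
two basic expressions are
\[
c=\eta(a,\Phi),\qquad\theta=\eta(\Phi,\Phi),\qquad\text{with}\qquad
\dot c=c\,\Phi,\qquad\dot\theta=[\Phi,\theta].
\]
By Lemma \ref{inject}, $c$ is injective on symmetric elements with a root in
$L$, and $\theta$ is injective on symmetric elements with hairs but no root.

\section{Cocycles on trees}

The goal of this section is the following vanishing theorem.

\begin{thm}\label{cells}
$H_{n-1}\bQ(n)=0$ for $2\le n\le2p-2$.
\end{thm}

Let $\U_n$ be the space of symmetric combinations of trees with one root in
$U$ and $n$ hairs. Then $\U=\bigoplus\U_n$ is a cocommutative graded Hopf
superalgebra, with $\U_n$ of parity $n$. The product concatenates roots and
shuffles hairs. The coproduct applies $\Delta$ to the root, which splits the
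tree in two, and takes the terms where the hairs of the first tree come first.
Let $x=y^*\otimes\Pi y\in\U_1$. Thus $x^n$ is a star with its root at the
center, summed over the orderings of its leaves, and $c(x^n)=x^{n-1}$. Both
$x$ and $t=x^2$ are primitive. More generally we write $x$ inside any word for
a letter whose partner is a one-letter hair, summing over the labelings of
these hairs. In such words $x$ behaves as a single odd variable.

Among the connected diagrams with one root and one cycle, let $\R$ be the span
of those whose cycle passes through the root. Put
\[Z_n=\{\zeta\in\U_n: d\zeta\in\R\},\qquad Z=\textstyle\bigoplus Z_n.\]
Clearly $x^n\in Z_n$. Finally let $\xi_n\in\U_n$ be the tree with root $z^*$
and one hair equal to $z\cdot x^{n-1}$, summed over the position of this hair.
It is primitive, and $c\,\xi_n=\pm x^{n-1}$. We prove the theorem in three
steps.

\begin{enumerate}
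\item[(1)] $Z$ is a subcoalgebra of $\U$ with $c(Z)\subset Z$, and $c$ is
injective on the primitives of $\U$.
\item[(2)] $\xi_n\notin Z_n$ for $3\le n\le2p-2$.
\item[(3)] $Z_n$ is spanned by $x^n$ for $n\le2p-2$, and has no nonzero
primitives if also $n\ge3$.
\end{enumerate}

\begin{proof}[Proof of (1)]
Contracting an edge at the root preserves $\R$. The expression
$\dot c=c\,\Phi$ contracts one edge and then merges a hair with the root, so
it takes trees into $\R$. Hence $c(Z)\subset Z$ by \eqref{leibniz}.

Extend the coproduct to diagrams with one cycle by keeping only the terms in
which the graph falls into two pieces. Then
$\Delta d=(d\otimes1+1\otimes d)\Delta$, since a bracket of hairs in different
pieces would reconnect them. A cycle through the root must go entirely to one
piece, so $\Delta\R\subset\R\otimes\U+\U\otimes\R$, where for the moment we
disregard the symmetry. It follows that $\Delta Z\subset Z\otimes Z$.

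Now let $\zeta$ be primitive. Every tree diagram is a product of trees with
roots in $L$, and the factors can be reordered modulo products with fewer
factors. Write $\zeta$ as a sum of such products with at most $r$ factors,
ordered by their smallest hair labels. The components of the iterated
coproduct with $r$ nonempty parts recover the terms with $r$ factors. If
$r\ge2$, these components vanish for every distribution of the labels, because
$\zeta$ is symmetric and primitive. So $\zeta$ has its root in $L$, and Lemma
\ref{inject} applies.
\end{proof}

\begin{proof}[Proof of (2)]
We construct a linear form that vanishes on $\R$ but not on $d\xi_n$. Let
$w=\eta(\Delta\theta)$, let $c^jw$ be the result of applying $\eta(-,\Phi)$ to
$w$ a total of $j$ times, and put
\[\Psi=\epsilon\,\eta(a,c^{n-3}w).\]
This expression uses $n-1$ hairs. It vanishes on $\R$, where the root has
length at least two. From $\dot\theta=[\Phi,\theta]$ we get
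$\dot w=[\Phi,w]+E\Delta\theta$, where
\[E(u\otimes u')=(-1)^{|u|}\bigl(\eta(u,\Phi)\,u'-u\,\eta(\Phi,u')\bigr)\]
for nonempty words $u,u'$, and $E=0$ if either word is empty. Any expression
containing $w$ vanishes on a tree, since $w$ contracts a loop. So
\eqref{leibniz} gives
\[\Psi(d\xi_n)=\pm\,\epsilon\,\eta(a,c^{n-3}E\Delta\theta)\,\xi_n.\]

To evaluate this, let $f=z\cdot x^{n-1}$ and $\beta=\lfloor(n-1)/2\rfloor$.
Then
\[
f=\sum_i(-1)^i\binom\beta i\,t^i\,z\,t^{\beta-i}\quad\text{or}\quad
f=\sum_i(-1)^i\binom\beta i\,t^i\,(zx+xz)\,t^{\beta-i}
\]
according as $n$ is odd or even. On $\xi_n$ the expression $\theta$ contracts
$f$ with a leaf. Up to an overall sign its value is $\Theta=f'+(-1)^{n-1}f''$,
where $f'$ is obtained from $f$ by deleting a final $x$ and $f''$ by deleting
an initial $x$. Words with no such $x$ are discarded. The relative sign is the
parity of $\Pi f$. Writing $\Theta=\sum_{r=0}^{n-2}\Theta_r\,x^rzx^{n-2-r}$,
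we find
\begin{equation}\label{Theta}
\begin{aligned}
\Theta_r&=(-1)^{\lceil r/2\rceil}\binom\beta{\lceil r/2\rceil}
&&\text{for $n$ odd},\\
\Theta_{2i}=0,\quad\Theta_{2i-1}&=(-1)^{i-1}\binom{\beta+1}i
&&\text{for $n$ even}.
\end{aligned}
\end{equation}

The remaining hairs are leaves, so each further $\Phi$ just deletes an $x$.
Thus $\Psi(d\xi_n)$ is, up to sign, the coefficient of $zx^{n-3}$ in
$E\Delta\Theta$. The two terms of $E(u\otimes u')$ cancel when $u$ ends with
$x$ and $u'$ begins with $x$. What is left is the coefficient of
$x\otimes zx^{n-3}$ in $\Delta\Theta$ minus that of $z\otimes x^{n-2}$. The
first is $\Theta_1-\Theta_0$ for $n$ odd and $\Theta_1$ for $n$ even. By
\eqref{Theta} it equals $(-1)^n(\beta+1)$. The second is
$\sum_r(-1)^r\Theta_r=(-1)^{n-1}(1-(-1)^\beta)$. Hence
\[
\pm\Psi(d\xi_n)=
\begin{cases}\beta+1&\text{for $\beta$ even},\\
\beta+3&\text{for $\beta$ odd}.\end{cases}
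\]
Here $1\le\beta\le p-2$. In the first case $0<\beta+1<p$, and in the second
$\beta+3$ is an even number less than $2p$. So $\Psi(d\xi_n)\ne0$ in $\F$.
\end{proof}

\begin{proof}[Proof of (3)]
We use induction on $n$, starting from $Z_0=\F$. By (1) and induction, the
primitives of $Z_n$ are multiples of $\xi_n$. For $n\ge3$ they vanish by (2).

The dual of $Z$ is a graded commutative algebra. Let $u$ and $v$ be dual to
$x$ and $t$. The monomial $u^ev^b$, with $e\in\{0,1\}$, takes the value
$\pm b!$ on $x^{2b+e}$, and this is nonzero for $2b+e<2p$. By induction these
monomials span the dual of $Z$ in degrees below $n$. For $n\le2$ there are
then no decomposables in degree $n$, so all of $Z_n$ is primitive and has
dimension one. For $n\ge3$ the decomposables are spanned by one monomial.
Since there are no primitives, $Z_n$ again has dimension one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cells}]
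By Lemma \ref{dictionary} we must show that a symmetric combination $\xi$ of
trees with $n+1$ hairs, no root, and $d\xi=0$ is zero. The element $\Phi\xi$,
in which the first hair is regarded as a root, is primitive in $\U_n$. By
\eqref{leibniz} we have $d(\Phi\xi)=\pm\Phi^2\xi\in\R$, so $\Phi\xi\in Z_n$.
If $n\ge3$, then $\xi=0$ by (3). If $n=2$, then $\Phi\xi$ is a multiple of
$x^2$. The two leaves of $x^2$ are not adjacent, so contracting them gives
zero. By symmetry $\theta\xi=0$, and again $\xi=0$.
\end{proof}

\section{Complexes of separating disks}

Let $M$ be a compact connected orientable $3$-manifold with a distinguished
boundary sphere, and let $C$ be a circle dividing this sphere into a left and
a right half. We call the $S^1\times S^2$ summands of $M$ its \emph{handles}.
We say that $M$ is \emph{free} if it is a connected sum of handles and one
ball. Write $A(M)$ for the mapping class group relative to the boundary,
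modulo sphere twists.

As in \cite{HW1}, let $\D(M,C)$ be the complex of isotopy classes of systems
of nontrivial disks with boundary $C$. Let $\Sph_c(M)$ be the complex of
sphere systems with connected complement. We use the following facts from
\cite{HW1}. They are not affected by the erratum, and the hypothesis made
there on the Poincar\'e conjecture is now always satisfied.

\begin{itemize}
\item Isotopy classes of systems disjoint from a given system are the same
whether taken in $M$ or in $M$ cut open along it (Theorem 2.2 and its proof).
\item If $M$ has $n$ handles, $\Sph_c(M)$ is $(n-2)$-connected, and $A(M)$ is
transitive on its simplices of each dimension (Propositions 3.2 and 3.3).
\item The subgroup of $A(M)$ fixing a system is $A$ of the cut-open manifold
(Proposition 3.4).
\end{itemize}

A separating disk has a left side and a right side, each with a distinguished
boundary sphere containing $C$. The disks of a system are ordered from left to
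right. Let $\E(M)\subset\D(M,C)$ be the full subcomplex on the separating
disks whose left side is free. Say that a complex has \emph{level} $h$ if its
reduced integral homology vanishes below degree $h-1$. Equivalently, its
augmented chain complex, graded by the number of vertices, has homology only
in degrees $\ge h$. Levels add under joins.

\begin{thm}\label{disks}
If $M$ has $n$ handles and is not free, then $\E(M)$ has level $n$.
\end{thm}

We use induction on $n$, the case $n=0$ being vacuous. Two auxiliary complexes
are needed. Let $M'$ have $m<n$ handles. Let $T$ be a set of its boundary
spheres, not containing the distinguished one, such that $M'$ is still not
free after these are filled with balls. Let $\E(M',T)$ be spanned by the
separating disks whose left side becomes free after the filling. Let
$\E'(M',T)$ be spanned by those that also have all of $T$ on one side. We
first show:

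\begin{enumerate}
\item[(1)] $\E(M',T)$ has level $m+|T|$.
\item[(2)] $\E'(M',T)$ has level $m+1$ if $T\ne\emptyset$.
\end{enumerate}

\begin{proof}[Proof of (1)]
For $T=\emptyset$ this is the induction hypothesis. Otherwise choose $S\in T$
and let $M''$ be $M'$ with $S$ filled in. Call a disk \emph{special} if it
becomes trivial in $M''$. The special vertices of $\E(M',T)$ are the disks
that have only $S$ on their left. They exist, no two of them are adjacent, and
the link of each is a copy of $\E(M'',T-S)$.

Step (1)(c) in the proof of \cite[Theorem 3.1]{HW1} gives a deformation
retraction of the complex of systems without special disks onto the link of
any one special disk. It only pushes disks across $S$, so it does not change
their images in $M''$. It therefore restricts to the nonspecial part of
$\E(M',T)$, which is the preimage of $\E(M'',T-S)$. Adding the stars of the
special vertices shows that $\E(M',T)$ is homotopy equivalent to a wedge of
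suspensions of $\E(M'',T-S)$. Now use induction on $|T|$.
\end{proof}

\begin{proof}[Proof of (2)]
A simplex of $\E(M',T)$ outside $\E'(M',T)$ has a leftmost disk $D$ that
separates $T$. Let $W$ and $Y$ be the left and right sides of $D$. The disks
to the left of $D$ form an arbitrary simplex of $\E(W)$, and those to its
right form an arbitrary simplex of $\E(Y,T\cap Y)$. Either may be empty.

Filter the relative chain complex by the number of handles and spheres of $T$
in $Y$. The graded pieces are sums of tensor products of the augmented chain
complexes of $\E(W)$ and $\E(Y,T\cap Y)$. Since $W$ is not free and
$T\cap Y\ne\emptyset$, the induction hypothesis and (1) show that their
homology lies in degrees $\ge m+1$. With (1) for $\E(M',T)$, this gives the
claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{disks}]
Let $P\subset\Sph_c(M)\times\E(M)$ be the union of the cells
$\Sigma\times\tau$ such that $\Sigma$ lies in a single complementary component
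of $\tau$. Fix $\Sigma$, with $j$ spheres. Let $M'$ be $M$ cut along $\Sigma$,
and let $T$ consist of the $2j$ new boundary spheres. The possible $\tau$ form
$\E'(M',T)$, which has level $n-j+1$ by (2). Filtering by $j$, we see that the
mapping cone of $P\to\Sph_c(M)$ has homology only in degrees
$\ge(j-1)+(n-j+1)=n$. Since $\Sph_c(M)$ has level $n$, so does $P$.

Let $P_0\subset P$ be the union of the cells for which $\Sigma$ is to the left
of every disk of $\tau$. Filter the mapping cone of $P_0\to\E(M)$ by the
number of handles to the right of the leftmost disk $D$ of $\tau$. If $D$ has
sides $W$ and $Y$, it contributes the tensor product of the augmented chain
complexes of $\Sph_c(W)$ and $\E(Y)$. As $Y$ has fewer than $n$ handles, this
has homology only in degrees $\ge n$. So $P_0\to\E(M)$ is surjective on
homology below degree $n$. This map factors through $P$, and hence $\E(M)$ has
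level $n$.
\end{proof}

\section{Proof of stability}

We begin with $\Aut(F_n)$. Put $\lambda=(2p-2)/(2p-1)$ if $\F=\F_p$ with $p$
odd, and $\lambda=1$ if $\F=\Q$. Pairs whose second member has index $-1$ are
read as absolute groups.

\begin{thm}\label{aut}
$H_i(\Aut(F_n),\Aut(F_{n-1});\F)=0$ for $i<\lambda n$.
\end{thm}

\begin{proof}
Filter $K(n)$ by the number of blocks. A marked graph with $b$ blocks is the
same thing as an unordered decomposition of $F_n$ into $b$ free factors,
together with a one-block marked graph for each factor. By Shapiro's lemma,
the associated graded complex of $K(n)\otimes^{\mathbb L}_{\Aut(F_n)}\F$ is
the rank $n$ part of
\[\bigoplus_b\Bigl(\bigl(\textstyle\bigoplus_{m\ge1}\bQ(m)\bigr)^{\otimes b}
\Bigr)_{h\Sigma_b}.\]
We have $\bQ(1)\simeq\F$, since $2$ is invertible. Let $\mathbf S(r)$ be the
rank $r$ part of the same construction with $\bQ(1)$ omitted. Stabilization
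adds a loop at the basepoint, so there is a spectral sequence
\begin{equation}\label{ss}
\bigoplus_r H_*(\Sigma_{n-r},\Sigma_{n-r-1};\F)\otimes H_*\mathbf S(r)
\ \Longrightarrow\ H_*(\Aut(F_n),\Aut(F_{n-1});\F).
\end{equation}

The ring $\bigoplus_mH_*(\Sigma_m;\F)$ is free graded commutative on the
generator of $H_0(\Sigma_1)$ and, when $p$ is finite, classes in
$H_i(\Sigma_m)$ with $i\ge m$ \cite{CLM}. So the first factor in \eqref{ss}
vanishes below degree $n-r$. For $2\le m\le2p-2$ the homology of $\bQ(m)$
starts in degree at least $m$, by Theorem \ref{cells}. For $m\ge2p-1$ it
starts in degree at least $m-1\ge\lambda m$. Hence $H_*\mathbf S(r)$ vanishes
below degree $\lambda r$, and the left side of \eqref{ss} vanishes below
degree $\lambda n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Write the three ranges as $i<\varphi(n)$. In each case $\varphi$ is affine, of
slope at most $1$, with $\varphi(0)\le0$. The homology of $\Aut(F_n)$ is
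finitely generated, so Theorem \ref{aut} gives (i) and (ii) for these groups.
Together with (W) it gives (iii).

Now let $M_n=M^s_{n,k}$ be a manifold that is not free. We may assume that $N$
has no handles. Let $\mathcal P_n$ be the cone on $\E(M_n)$, with the trivial
left disk as cone point and as leftmost vertex. This is a contractible complex
with an action of $A(M_n)$. Attaching a handle along the left half of the
distinguished sphere gives an equivariant map
$\mathcal P_{n-1}\to\mathcal P_n$.

Filter $\mathcal P_n$ by the number $r$ of handles to the right of the
leftmost disk of a simplex. The vertices with a given $r$ form one orbit. This
follows from transitivity on $\Sph_c(M_n)$, applied to a system of $n-r$
spheres in the left side. The stabilizer of such a vertex is
$\Aut(F_{n-r})\times A(M_r)$. The simplices having it as leftmost vertex
contribute the augmented chain complex of $\E(M_r)$, on which the first factor
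acts trivially. Let $\mathbf B_r$ be the homotopy orbits of this chain complex
under $A(M_r)$. By Theorem \ref{disks} its homology lies in degrees $\ge r$.

The map $\mathcal P_{n-1}\to\mathcal P_n$ preserves $r$, and on stabilizers it
is the standard stabilization of the first factor. So the relative chains of
$(A(M_n),A(M_{n-1}))$ have a filtration with graded pieces
\[C_*(\Aut(F_{n-r}),\Aut(F_{n-r-1});\Lambda)\otimes^{\mathbb L}\mathbf B_r .\]
These have no homology below degree $\varphi(n-r)+r\ge\varphi(n)$, which
proves the vanishing statement.

It follows that $H_i(A^s_{n,k};\Lambda)$ maps isomorphically to its colimit
over $n$ once $i+1<\varphi(n+1)$. These are the three inequalities in the
theorem. Filling in a boundary sphere or a solid torus summand commutes with
stabilization in $n$, and is an isomorphism on $H_i$ for large $n$ by
\cite[Theorem 1.1]{HW2}. It is therefore an isomorphism in our range. The
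stabilizations in $s$ and $k$ are right inverses to these filling maps.
\end{proof}

\begin{cor}\label{rational}
If $N=S^3$ and $0<i<n$, then $H_i(A^s_{n,k};\Q)=0$ and $H_i(\Out(F_n);\Q)=0$.
\end{cor}

\begin{proof}
The first group is the stable group $H_i(\Aut(F_\infty);\Q)$, which is zero by
\cite{G}. The map $\Aut(F_n)\to\Out(F_n)$ is onto in rational homology
\cite[Theorem 2.4]{CHKV}.
\end{proof}

\section{Unstable classes}

From now on $N=S^3$. The stabilizations in $k$ and $s$ are split injective,
compatibly with stabilization in $n$. So it suffices to prove Theorem
\ref{B}(i) for $A^1_{n,1}$ and Theorem \ref{B}(ii) for $\Aut(F_n)$.

\begin{proof}[Proof of Theorem \ref{B}(i)]
Let $M=M^1_{n,1}$, and now let $C$ be a meridian of the boundary torus. The
complex $\D=\D(M,C)$ is contractible, by step (2) in the proof of
\cite[Theorem 3.1]{HW1}. The disks of a $j$-simplex are ordered around $C$.
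Cutting along them turns the torus into spheres $S_0,\dots,S_j$, and omitting
the $i$th disk glues $S_i$ to $S_{i+1}$ along a disk, with indices mod $j+1$.

Let $B=\Q[e]/(e^2)$ be the Frobenius algebra with coproduct
$1\mapsto1\otimes e+e\otimes1$ and $e\mapsto e\otimes e$. Suppose a component
of the cut-open manifold has $h$ handles and contains $r$ of the spheres
$S_i$. Assign to it the iterated coproduct of $(2e)^h$ in $B^{\otimes r}$. A
$j$-simplex then determines an element of $B^{\otimes(j+1)}$. By the Frobenius
identities, gluing two spheres corresponds to multiplying the two factors. We
obtain an $A(M)$-invariant chain map from $C_*(\D;\Q)$ to the normalized
Hochschild complex of $B$, and hence a map $H_n(A(M);\Q)\to HH_n(B)$.

Let $\D_c\subset\D$ consist of the systems with connected complement. It has
one orbit of $j$-simplices for each $0\le j\le n$, with stabilizer
$A^{j+2}_{n-j,0}$ \cite[Propositions 3.3 and 3.4]{HW1}. The spectral sequence
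for its equivariant homology has $E^1_{j,q}=H_q(A^{j+2}_{n-j,0};\Q)$. The
differential $d^1$ on $E^1_{n,0}=\Q$ is $\sum_{i=0}^n(-1)^i$, which is zero
for odd $n$. For $r\ge2$ the target of $d^r$ is a subquotient of
$H_{r-1}(A^{n-r+2}_{r,0};\Q)$, which is zero by Corollary \ref{rational}. So
the top simplex survives and gives a class in $H_n(A(M);\Q)$. Its image in the
normalized Hochschild complex is $1\otimes e^{\otimes n}$. This is not a
boundary, since all boundaries in that degree are multiples of
$e\otimes e^{\otimes n}$.
\end{proof}

For part (ii) we return to diagrams over $\F=\F_p$, and put $m=2p-2$. Let
$\xi$ be $\xi_{2p-1}$ with its root $z^*$ regarded as a hair with label $0$.
It has $2p$ hairs, all of them even. Let $\Xi_j$ be the disjoint union of $j$
copies of $\xi$, summed over the unordered partitions of $2pj$ labels into
sets of size $2p$.

\begin{lem}\label{cocycle}
The element $\xi$ is symmetric and nonzero, and $d\,\Xi_j=0$ for all $j\ge1$.
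\end{lem}

\begin{proof}
Here $\beta=p-1$, so $(-1)^i\binom\beta i=1$ in $\F_p$. Thus
$z\cdot x^m=\sum_it^izt^{\beta-i}$, and all the coefficients in \eqref{Theta}
equal $1$. So for every ordered pair of hairs, the contraction $\eta_{ij}\xi$
is the star $x^m$ on the remaining labels. In particular $\xi\neq0$. Every
permutation of $\xi$ has these same contractions, so $\xi$ is symmetric by
Lemma \ref{inject}. Moreover $\theta\,\Xi_j=\pm x^m\sqcup\Xi_{j-1}$, where
$\sqcup$ is disjoint union summed over the distributions of the labels.

On symmetric elements with one root, let $\delta=d\pm[\Phi,a]$ be the
Chevalley--Eilenberg differential for the adjoint action on the root. The
analogue of \eqref{leibniz} for $\delta$ has $\dot e-[\Phi,e]$ in place of
$\dot e$, computed now with $\dot a=[\Phi,a]$. For $e=\theta$ this difference
is zero, and for $e=c$ it is $-a\theta$. Hence
\begin{equation}\label{delta}
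\theta d=\pm\,\delta\theta,\qquad c\,\delta=\pm\,\delta c\pm a\theta .
\end{equation}
Since $\theta$ is injective, it is enough to show that
$\delta(x^m\sqcup\Xi_{j-1})=0$.

First, $\delta(x^m)=0$. The terms in which a leaf acts on its own partner in
the root contain $[y,y^*]$. They vanish by the cut relation for a tripod with
leaves $y$, $y^*$ and a new letter. Each pair of leaves $y_1,y_2$ contributes
three further terms: the two leaves are bracketed, or $y_2$ acts on $y_1^*$,
or $y_1$ acts on $y_2^*$. After renaming letters, these are the terms of the
cut relation for a tripod with leaves $y_1,y_2,y^*$. Its derivation is
\[y\mapsto[y_1,y_2],\qquad y_1^*\mapsto[y_2,y^*],\qquad
y_2^*\mapsto[y_1,y^*],\]
and it is applied to the star in which the two leaves have been replaced by
the single hair $y$. This proves the case $j=1$, that is, $d\xi=0$.

Next, for $\zeta\in\U$ let $\rho\zeta\in\U$ be the part of
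$\delta(\xi\sqcup\zeta)$ that joins the two trees. The operator $\rho$ is an
odd derivation of $\U$, because a hair of $\xi$ is either bracketed with a
hair of one factor or acts on the root as a derivation. The element $\rho x$
has its root in $L$. Apply the second formula of \eqref{delta} to
$\xi\sqcup x$. As $\delta(\xi\sqcup1)=\pm\, d\xi\sqcup1=0$, we get
$c(\rho x)=\pm x\cdot x^m$. The element $x^{2p}=t^p$ is primitive in
characteristic $p$, and $c(x^{2p})=x^{m+1}$. Since $c$ is injective on
primitives, $\rho x=\pm x^{2p}$. Therefore $\rho t=\pm(x^{2p}x-xx^{2p})=0$,
and so $\rho(x^m)=0$.

Finally, $\delta(x^m\sqcup\Xi_{j-1})$ is, up to signs, the sum of
$\delta(x^m)\sqcup\Xi_{j-1}$, $x^m\sqcup d\,\Xi_{j-1}$ and
$\rho(x^m)\sqcup\Xi_{j-2}$. All three vanish, the second by induction on $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(ii)]
Let $n=(2p-1)j$. By Lemmas \ref{dictionary} and \ref{cocycle}, $\Xi_j$ is an
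invariant cocycle on $K_{mj}(n)$. It is supported on graphs with exactly $j$
blocks, each of rank $2p-1$. In particular it vanishes on graphs with a loop
at the basepoint, and so defines a class in
$H^{mj}(\Aut(F_n),\Aut(F_{n-1});\F_p)$.

Since $\xi\ne0$, there is a class $v\in H_m\bQ(2p-1)$ with $\xi(v)=1$. The
product $v^j$ lies on the left side of \eqref{ss} in degree $mj=\lambda n$.
That side vanishes in all lower degrees, so $v^j$ is the leading term of a
relative cycle supported on graphs with at least $j$ blocks. The value of
$\Xi_j$ on this cycle is $\pm\xi(v)^j=\pm1$. Hence
$H_{mj}(\Aut(F_n),\Aut(F_{n-1});\F_p)\ne0$. The relative homology with
$\Z_{(p)}$ coefficients vanishes in lower degrees by Theorem \ref{A}, so it is
nonzero in degree $mj$.
\end{proof}

\end{document}
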